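\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\zb}{{\bar z}}
\newcommand{\ls}{\lesssim}
\newcommand{\mm}{\mathfrak m}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\bP}{\mathbf P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sv}{\mathsf v}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
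\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Quantized blow-up rates without symmetry]{Quantized blow-up rates for the harmonic map heat flow into $\Sp$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite time singularities of the harmonic map heat flow from the plane into the two-sphere, for arbitrary data of finite energy. Unless the energy concentrates faster than every power of $T-t$, there is exactly one outermost bubble. It has degree $\pm1$, it converges without passing to subsequences, and its scale is asymptotic to $\kappa(T-t)^n|\log(T-t)|^{-2n/(2n-1)}$ for an integer $n\ge1$. Nothing is assumed about symmetry, the size of the energy, or the number and orientations of the bubbles. The same classification holds at a partially free boundary.
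\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper describes how solutions of the harmonic map heat flow
\begin{equation}\label{HMF}
\pd_tu=\Delta u+|\na u|^2u,\qquad u:\Omega\times[0,T)\to\Sp,
\end{equation}
become singular. The domain $\Omega$ is either $\R^2$, or the half plane $\R^2_+$ with the partially free boundary conditions
\begin{equation}\label{FB}
u\in\Sigma,\qquad \pd_{x_2}u\perp T_u\Sigma\qquad\text{on }\pd\R^2_+\times(0,T),
\end{equation}
where $\Sigma=\{u_3=0\}$ is the equator; see Chen--Lin \cite{CL}. Equation \eqref{HMF} governs the director of a nematic liquid crystal when the motion of the fluid is neglected.

By Struwe's theory \cite{St85}, data of finite energy on $\R^2$ produce a unique solution which is smooth for $0<t<T$. If the maximal time $T$ is finite, then $u(t)$ converges to a body map $u_*$, smoothly away from finitely many singular points $x_j$, and
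\[
|\na u(t)|^2dx\rightharpoonup|\na u_*|^2dx+\sum_j\mm_j\delta_{x_j}.
\]
Along sequences of times each mass $\mm_j$ splits into a tree of harmonic spheres \cite{DT,JLS}. This theory does not say which spheres occur, or at what speed they shrink. For general targets the bubbles need not even converge \cite{TopW}.

The first singular solutions are due to Chang--Ding--Ye \cite{CDY}. Using formal asymptotics in the equivariant class, van den Berg--Hulshof--King \cite{BHK} predicted that the bubble has degree one and that its scale is one of
\begin{equation}\label{rates}
\la_n(t)=\kappa\,\frac{(T-t)^n}{|\log(T-t)|^{\frac{2n}{2n-1}}},\qquad n=1,2,\dots
\end{equation}
Rapha\"el--Schweyer \cite{RS1,RS2} realized all these rates by corotational solutions. Without symmetry, solutions with the rate $\la_1$ were constructed by D\'avila--del Pino--Wei \cite{DPW}. Their gluing method was carried over to the nematic liquid crystal flow by Lai--Lin--Wang--Wei--Zhou \cite{LLWWZ}. Lin--Sire--Wei--Zhou \cite{LSWZ}, whose work is our starting point, found the same rate and profile for half bubbles on a partially free boundary.

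These constructions raise the question whether every singularity must look like this. Under equivariant symmetry, several restrictions are known: the scale is $o(T-t)$ \cite{AHM}, there is a single bubble \cite{vdH}, and higher equivariance classes do not blow up in finite time \cite{Sam}. Without symmetry, the available results concern continuity of the body map \cite{W2,RWW} and upper bounds for the scale. For flows with small antiholomorphic energy, Song--Waldron \cite{SW} proved the bound $O(T-t)$, and He--Li--Song \cite{HLS} recently improved it to $O((T-t)|\log(T-t)|^{-1/2})$.

\subsection*{Main results}
Let
\[
W(y)=\frac1{1+|y|^2}\big(2y_1,\,2y_2,\,|y|^2-1\big),\qquad\int_{\R^2}|\na W|^2=8\pi .
\]

\begin{theorem}\label{thm1}
Let $u$ be a solution of \eqref{HMF} on $\R^2$ with finite energy. Let $x_0$ be a singular point at the maximal time $T<\infty$, with mass $\mm$. Then exactly one of the following holds.
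\begin{enumerate}
\item[(i)] There are an integer $n\ge1$, a constant $\kappa>0$ and $Q\in O(3)$ such that, with $\la_n$ as in \eqref{rates}, the maps $u^t(y)=u(x_0+\la_n(t)y,t)$ satisfy
\[
u^t\to QW\ \text{ in }C^\infty_{\rm loc}(\R^2\setminus\{0\}),\qquad
|\na u^t|^2dy\rightharpoonup|\na W|^2dy+(\mm-8\pi)\delta_0
\]
as $t\to T$. Moreover $QW(\infty)=u_*(x_0)$.
\item[(ii)] For every $N\ge1$, the energy of $u(t)$ in the disc of radius $(T-t)^N$ about $x_0$ tends to $\mm$. The map $u_*$ is of class $C^\infty$ near $x_0$.
\end{enumerate}
\end{theorem}

In both cases we obtain an upper bound for the scale, which is sharp by \cite{RS1,DPW}.

\begin{cor}\label{cor1}
For every singular point and every $\eta>0$ there is $C$ such that, for $t$ near $T$, the disc of radius $C(T-t)|\log(T-t)|^{-2}$ about $x_0$ carries energy at least $\mm-\eta$.
\end{cor}

\begin{cor}\label{cor2}
The same alternative holds at every interior or boundary singular point of a finite energy solution of \eqref{HMF}--\eqref{FB}. At a boundary point, in case \textup{(i)}, the limit is a half bubble of energy $4\pi$, which maps $\R^2_+$ onto a hemisphere bounded by $\Sigma$.
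\end{cor}

\begin{remark}\leavevmode
\begin{itemize}
\item Outside case \textup{(ii)}, the outermost bubble cannot have higher degree, cannot be a cluster of separate bubbles, and cannot keep rotating. The theorem allows further bubbles at its center, at scales $o(\la_n)$.
\item We do not know whether case \textup{(ii)} occurs. We do not treat the system coupled with the fluid.
\end{itemize}
\end{remark}

\subsection*{Roadmap to the proof}
We never resolve the bubble tree. Outside the smallest disc containing it, the stereographic coordinate of $u$ is
\[
w\approx V(x,t)+P^+(t)/z+P^-(t)/\zb ,
\]
where $V$ is a smooth background (Section \ref{sec-exp}). The tree enters only through Lemma \ref{lem-static}, an estimate for maps with small tension that allows any number of bubbles of either orientation. This lemma is inspired by Topping's use of the Hopf differential \cite{Top97,Top04} and by Waldron's \L ojasiewicz inequalities \cite{W1}. Its proof uses level sets in place of an induction on bubbles.

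In Section \ref{sec-diss} a relative energy identity gives a bound for the dissipation which is sharp, including the logarithm. In Section \ref{sec-prof} we deduce that a renormalized second moment of the energy is almost conserved. For holomorphic maps this quantity is a form of the angular momentum of the Landau--Lifshitz equation \cite{PT}. It is positive on all limit configurations except for a centered bubble of degree $\pm1$, possibly with a point mass at its center. Since it vanishes at time $T$, the profile is determined.

In Section \ref{sec-dyn} we derive the equations for $P^\pm$. They correspond to the reduced equations in \cite{BHK,DPW,LSWZ}, but here they are shown to hold for an arbitrary solution.

\section{Notations and preliminaries}

We take $x_0=0$ and shift time so that $T=0$. We write $z=x_1+ix_2=re^{i\theta}$, and $\CC_\rho(t)=B_\rho\times(t-\rho^2,t)$ with $B_\rho=\{r<\rho\}$. We fix a radial cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_\varrho=\chi(\cdot/\varrho)$. Constants in $\ls$ and $O(\cdot)$ may depend on the solution and on fixed parameters. The energy is bounded by $E_0$.

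Let $\tau=\Delta u+|\na u|^2u$. We make $T_u\Sp$ a complex line by letting $i$ act as $u\,\times$. We denote by $D$ the covariant derivative and by $\langle\cdot,\cdot\rangle$ the real inner product. With $p=\frac12(u_{x_1}-iu_{x_2})$ and $q=\frac12(u_{x_1}+iu_{x_2})$,
\begin{equation}\label{pq}
\tau=4D_\zb p=4D_zq,\qquad|\na u|^2=2|p|^2+2|q|^2,\qquad J:=u\cdot u_{x_1}\times u_{x_2}=|p|^2-|q|^2 .
\end{equation}
The reflection $z\mapsto\zb$ exchanges $p$ and $q$, and all superscripts $\pm$ below. In a holomorphic stereographic coordinate $w$ we have $p=w_z\pd_w$, $q=w_\zb\pd_w$ and
\[
\tau=\big(\Delta w+4\Gamma(w)w_zw_\zb\big)\pd_w,\qquad\Gamma(w)=-\frac{2\bar w}{1+|w|^2},\qquad g(w):=|\pd_w|^2=\frac4{(1+|w|^2)^2}.
\]
We often omit the factor $\pd_w$.

\subsection*{The concentration scale}
The flow satisfies $\iint|\tau|^2\le E_0$ and
\begin{equation}\label{locen}
\frac d{dt}\int\phi|\na u|^2=-2\int\phi|\tau|^2-2\int(\na\phi\cdot\na u)\cdot\tau .
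\end{equation}
It follows that the energy in $B_{c\sqrt{|t|}}$ tends to $\mm$ for every $c>0$. Fix a small absolute constant $\ve_0$ and define $\la(t)$ by
\[
\int_{B_{\la(t)}}|\na u(t)|^2=\mm-\ve_0 .
\]
The function $\la$ is continuous because $u(t)$ is real analytic, and $\la=o(\sqrt{|t|})$. For some $r_1>0$ and all $t$ near $0$, the energy in $B_{2r_1}\setminus B_\la$ is at most $2\ve_0$. By $\ve$-regularity \cite{St85},
\begin{equation}\label{epsreg}
r^j|\na^ju(x,t)|\le C_j\sqrt{\ve_0}\qquad\text{if $r,|t|$ are small and }\la\le r/4\text{ on }[t-r^2,t].
\end{equation}
We also use the static version \cite[Lemma 2.1]{DT}: on a disc of radius $2\rho$ with small energy, $\rho\|\na^2u\|_{L^2(B_\rho)}\le C\|\na u\|_{L^2(B_{2\rho})}+C\rho\|\tau\|_{L^2(B_{2\rho})}$. The order of the singularity is
\[
\nu=\sup\{a:\la(t)=O(|t|^a)\}\in[\tfrac12,\infty].
\]

\subsection*{Two elementary estimates}
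Let $G$ be a bounded set of finite perimeter. The degree of $u|_G$ is an integer valued function on $\Sp$, with total variation at most $\int_{\pd G}|\na u|$. Subtracting its median and using the isoperimetric inequality, we get
\begin{equation}\label{iso}
\dist\Big(\int_GJ,4\pi\Z\Big)+\Big|\int_GJu\Big|\le C\Big(\int_{\pd G}|\na u|\Big)^2 .
\end{equation}

Next regard $q$ as a vector in $\R^3$ and set $Z=q-\sqrt{-1}\,u\times q\in\mathbb C^3$. Then $|\pd_zZ|\le C(|\tau|+|\na u||q|)$. In a chart, $Z$ is $w_\zb$ times a smooth nonvanishing function of $w$. One computes
\[
\Im(\zb Z)=\tfrac12(u_\theta-u\times ru_r),\qquad\Re(\zb Z)=u\times\Im(\zb Z).
\]
The conservation law $\dv(u\times\na u)=u\times\tau$ (see \cite{Chen}) therefore gives
\begin{equation}\label{res}
\Big|\int_0^{2\pi}\zb Z\,d\theta\Big|\le Cr\|\tau\|_{L^2(B_r)}+C\osc_{\pd B_r}u\int_{\pd B_r}|q| .
\end{equation}

\section{Maps with small tension}

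\begin{lemma}\label{lem-static}
Let $u:\R^2\to\Sp$ be smooth, with bounded gradient, energy at most $E_0$, and $\|\tau/\langle x\rangle\|_{L^2}\le\delta$. Then
\begin{equation}\label{hopf}
\big\||p||q|\big\|_{L^{2,\infty}(B_4)}\ls\delta .
\end{equation}
Suppose also that $\delta\le1$ and that $u(B_4\setminus B_1)$ lies in a hemisphere. Put
\[
\alpha^+=\|p\|_{L^4(B_3\setminus B_2)}+\delta,\qquad\alpha^-=\|q\|_{L^4(B_3\setminus B_2)}+\delta .
\]
Then, with constants and an exponent $\sigma\in(0,1)$ depending only on $E_0$,
\begin{gather}
\alpha^+\alpha^-\ls\delta,\qquad\int_{B_3}|q|\ls(\alpha^-)^\sigma,\label{st1}\\
\dist\Big(\int_{B_2}|q|^2,4\pi\Z\Big)+\Big|\int_{B_2}|q|^2u\Big|\ls(\alpha^-)^2+(\alpha^-)^{2\sigma}\delta^{1-\sigma}.\label{st2}
\end{gather}
The same bounds hold with $(p,\alpha^+)$ in place of $(q,\alpha^-)$.
\end{lemma}

\begin{proof}
The Hopf differential $p\bar q$ is integrable and $|\pd_\zb(p\bar q)|\le|\tau||\na u|$. Cauchy's formula gives \eqref{hopf}.

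\emph{Step 1: level sets.} Where $q\ne0$, \eqref{pq} and the curvature identity $[D_z,D_\zb]=J/2$ give
\[
\Delta\log|q|=J+\dv Y,\qquad|Y|\le|\tau|/|q|.
\]
Let $F=\log(|q|/\langle x\rangle)$. Testing the equation of $F$ with the compactly supported function $F_y=\min\{(F-y)_+,1\}$, we find
\begin{equation}\label{level}
\int_{\{y<F<y+1\}}|\na F|^2\ls1+\delta^2e^{-2y}.
\end{equation}
Let $q_0$ be the largest number such that $|q|\ge q_0$ on three quarters of $B_4$, and put $\mathsf q=q_0+\delta$. Define $\mathsf p$ in the same way. Then $\mathsf p\mathsf q\ls\delta$ by \eqref{hopf}. Also $\mathsf q\ls\alpha^-$, since $B_3\setminus B_2$ fills more than a quarter of $B_4$.

Let $m(y)=|B_4\cap\{F>y\}|$. For $y\ge\log\mathsf q$, the Sobolev--Poincar\'e inequality and \eqref{level} give
\[
m(y+1)\ls\|\na F_y\|^2_{L^1(B_4)}\ls m(y)-m(y+1).
\]
Hence, for some $c\in(0,1)$,
\begin{equation}\label{tail}
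|B_4\cap\{|q|>y\}|\ls(\mathsf q/y)^c\qquad(y>0).
\end{equation}
Splitting at $|q|=\sqrt{\mathsf q}$ and using the energy bound proves the second part of \eqref{st1}.

On $B_4\setminus B_1$ choose a chart with $|w|\le1$. There $\|\Delta w\|_{L^{3/2}}\ls\delta$ by \eqref{hopf}. So $w_\zb$ differs from an antiholomorphic function by $O(\delta)$ in $L^6$. That function is $O(\mathsf q)$ in $L^{c/2}$ by \eqref{tail}, hence uniformly on $B_3\setminus B_2$. Thus $\alpha^-\ls\mathsf q$, and likewise $\alpha^+\ls\mathsf p$. This proves \eqref{st1}.

\emph{Step 2: separating the orientations.} Write $\alpha=\alpha^-$ and $H=|q|/\max\{|p|,\alpha\}$. For $1<h<2$ and $2<\varrho<3$ let $G=B_\varrho\cap\{H>h\}$. Then
\begin{equation}\label{fold}
\int_{B_\varrho}\big||q|^2+J\mathbf 1_G\big|\ls\alpha^2+\int_{B_3}\min\{|p|,|q|\}^2 .
\end{equation}
By \eqref{hopf} and \eqref{tail}, the part of $B_3$ where $\min\{|p|,|q|\}\ge2^j\alpha$ has measure $\ls m_j:=\min\{2^{-cj},\delta^2(2^j\alpha)^{-4}\}$. Summing two geometric series, we get
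\[
S:=\alpha+\sum_{j\ge0}2^j\alpha\,m_j^{1/2}\ls\alpha+\alpha^\sigma\delta^{(1-\sigma)/2}
\]
for any $\sigma\le c/(4-c)$. The right side of \eqref{fold} is $O(S^2)$.

On the set where $1\le H\le2$ and $2^j\alpha\le|q|<2^{j+1}\alpha$, the integral of $|\na H|^2$ is bounded, by \eqref{level} for $p$ and $q$. For $j\ge2$ we have $|p|\ge|q|/2$ on this set. By the coarea formula we can therefore choose $h$ and $\varrho$ with
\[
\int_{\pd G}|\na u|\ls\alpha+\int_{B_3\cap\{1\le H\le2\}}|q||\na H|\ls S .
\]
Now \eqref{iso} and \eqref{fold} give \eqref{st2}.
\end{proof}

For $e\in\Sp$ define the renormalized second moment
\begin{equation}\label{def-M}
\MM_\varrho[u]=\int\phi|\na u|^2-\psi\,(1-u\cdot e),\qquad\phi=r^2\chi_\varrho,\quad\psi=2\phi'/r .
\end{equation}

\begin{lemma}\label{lem-rigid}
Let $\omega:\R^2\to\Sp$ be harmonic with finite energy and $\omega(\infty)=e$. Let the coordinate $w$ vanish at $e$. Then $\lim_{\varrho\to\infty}\MM_\varrho[\omega]\ge0$. Equality holds only if $w=P/z$ or $w=P/\zb$ with $P\in\mathbb C$.
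\end{lemma}

\begin{proof}
After a reflection we may assume that $w=P/z+O(r^{-2})$ is rational of degree $k\ge1$. The harmonic map equation gives $\Delta(1-\omega\cdot e)=|\na\omega|^2\omega\cdot e$, so
\[
\MM_\varrho=\int\phi|\na\omega|^2(1-\omega\cdot e)+\int r(\phi'/r)'(1-\omega\cdot e).
\]
Since $1-\omega\cdot e=2|w|^2/(1+|w|^2)$, the last integral tends to $-8\pi|P|^2$.

Let $z_1(\xi),\dots,z_k(\xi)$ be the solutions of $1/w=\xi$, and put $S(\xi)=\sum|z_j(\xi)|^2$. Changing variables,
\[
\lim\MM_\varrho=16\int_{\mathbb C}\frac{S(\xi)-|P|^2|\xi|^2}{(1+|\xi|^2)^3}\,d\xi .
\]
The function $S/|\xi|^2=\sum|z_j/\xi|^2$ is subharmonic on $\mathbb C\setminus\{0\}$ and tends to $|P|^2$ at infinity. Its circular means are therefore at least $|P|^2$, which proves the inequality.

In the case of equality the circular means of $S$ equal $|P|^2|\xi|^2$. Then $S(0)=0$, so all poles of $w$ lie at the origin and $S\asymp|\xi|^{2/k}$ near $0$. This forces $k=1$.
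\end{proof}

\section{Expansion near the singular point}\label{sec-exp}

\begin{prop}\label{prop-typeII}
We have $\nu>1/2$. Moreover $\int_{-s}^0\int_{B_{\sqrt{|t|}}}|\tau|^2\ls s^\gamma$ for some $\gamma>0$.
\end{prop}

\begin{proof}
We follow the scheme of \cite{W2}, with a stronger static inequality. Put $s=|t|$ and
\[
\Theta(t)=\int|\na u|^2e^{-r^2/4s},\qquad\mathsf D^2=s\int\Big|\tau-\frac{ru_r}{2s}\Big|^2e^{-r^2/4s}.
\]
Then $s\Theta'=-2\mathsf D^2$ by \cite{St88}, and $\Theta\downarrow\mm$. Pairing $\tau-ru_r/2s$ with $ru_re^{-r^2/4s}$ and integrating by parts gives, as in \cite{W2},
\begin{equation}\label{wp}
\int\Big(\frac{r^2}s|\na u|^2+s|\tau|^2\Big)e^{-r^2/4s}\ls\mathsf D^2 .
\end{equation}
Between the times $t$ and $-\la(t)^2$, the quantity $\int\chi_{\la(t)/2}|\na u|^2$ increases by at least $\ve_0/2$. By \eqref{locen} and \eqref{wp},
\begin{equation}\label{la-Theta}
\la(t)^2/s\ls\Theta(t)-\mm .
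\end{equation}

Let $\Theta_j=\Theta(-2^{-j})-\mm$. Choose $t\in[-2^{-j},-2^{-j-1}]$ with $\mathsf D^2\ls\Theta_j-\Theta_{j+1}$ and $s\|\tau\|_{L^2}^2=o(1)$, and rescale so that $s=1$. On dyadic annuli in $B_1\setminus B_{2\la}$, static $\ve$-regularity shows that $u$ has oscillation $O(\sqrt{\ve_0})$ and that $r\na u$ has $L^4$ mean $O(\sqrt{\ve_0})$. Lemma \ref{lem-static} applies to $u(2\la\,\cdot)$ with $\delta\ls\la\mathsf D+o(\la^2)$. After a reflection $\alpha^-\le\alpha^+$, so that $(\alpha^-)^2\ls\delta$.

On the cylinder with coordinates $(\log r,\theta)$, the $H^1$ norm of a compactly supported function is bounded by the $L^2$ norms of its Cauchy--Riemann derivative and of its circular mean. Apply this to $\zb Z$, cut off in $B_{6\la}\setminus B_{4\la}$ and in $B_1\setminus B_{1/2}$, and use \eqref{res}. The terms containing $|\na u||q|$ and $\osc u$ are absorbed because $\ve_0$ is small. With \eqref{wp} we obtain
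\[
\int_{B_1\setminus B_{4\la}}|q|^2\ls(\alpha^-)^2+\mathsf D^2 .
\]
Choose $\varrho\in[\frac12,1]$ with $\int_{\pd B_\varrho}|\na u|\ls\mathsf D$. Since $|\na u|^2=4|q|^2+2J$, \eqref{st2} and \eqref{iso} show that the energy in $B_\varrho$ is within $O(\delta+\mathsf D^2)$ of $8\pi\Z$. By \eqref{wp}, so is $\Theta(t)$. Hence $\mm\in8\pi\Z$, and \eqref{la-Theta} gives
\[
\Theta_{j+1}\ls\Theta_j^{1/2}(\Theta_j-\Theta_{j+1})^{1/2}+o(\Theta_j).
\]
Thus $\Theta_j$ decays geometrically. Both claims follow from \eqref{la-Theta} and \eqref{wp}.
\end{proof}

Let $a>1/2$, and let $\ve>0$ be small depending on $a$. Suppose that $\bar\la(s)\ge\la(-s)$ for small $s$, and that
\begin{equation}\label{major}
\bar\la(s)s^{-a+\ve}\text{ is nondecreasing},\qquad\bar\la(s)s^{-a-\ve}\text{ is nonincreasing}.
\end{equation}
Put $N=\lfloor2a-1\rfloor$. Given a complex valued polynomial $\pi(x)$ of degree at most $N$, consider the formal solution of $w_t=\Delta w+4\Gamma(w)w_zw_\zb$ with $w(\cdot,0)=\pi$. Let $V[\pi]$ be its Taylor polynomial of parabolic degree $N+1$. The map $\pi\mapsto V[\pi]$ commutes with parabolic scaling, and its differential at $0$ is the caloric extension.

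\begin{prop}\label{prop-exp}
The map $u_*$ is continuous at $0$. For some $\gamma\in(0,1)$ and small $r,|t|$,
\begin{equation}\label{holder}
r|\na u|+r^2|u_t|\ls(\bar\la(|t|)/r)^{1/2}+r^\gamma\qquad\text{if }r\ge C\bar\la(|t|).
\end{equation}
Let the coordinate $w$ vanish at $e=u_*(0)$. There are polynomials $\pi_s=\pi_0+\pi'_s$ such that
\begin{equation}\label{expansion}
r^{j+2k}\big|\na^j\pd_t^k(w-V[\pi_s])\big|\le C_{j,k}\,\bar\la(s)/r\qquad\text{in }\CC_{\sqrt s}(0)\cap\{r\ge C\bar\la(s)\}.
\end{equation}
Here $\pi_0$ is independent of $s$, has degree less than $2a-1$, and vanishes at $0$. The polynomial $\pi'_s$ is homogeneous of degree $2a-1$, and is zero if $2a\notin\Z$. It satisfies $|\pi'_s-\pi'_{s'}|\ls\bar\la(s)s^{-a}$ for $s'\asymp s$, so that $|\pi'_s|\ls s^{-\ve}$.
\end{prop}

\begin{proof}
\emph{Step 1: a linear equation valid across the bubbles.} Let $U$ be a smooth map into $\Sp$, and put $\RR=U\times(U_t-\Delta U)$, $d=u-U$ and $v=U\times u$. The conservation law gives
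\begin{equation}\label{eq-v}
v_t-\Delta v=\dv G-F-\RR,\qquad G=d\times\na(u+U),\quad F=d\times(u+U)_t .
\end{equation}
We work in $\CC=\CC_\rho(t_1)$, with $\La=C_1\bar\la(|t_1|+\rho^2)\ll\rho$. For $\beta\in\{\frac12,1\}$ let $X=\sup_\CC(r/\rho)^\beta|d|$. For dyadic $\varrho\in[\La,\rho]$ put
\[
\eta_\varrho=\sup_{r\asymp\varrho}\big(r|\na u|+r^2|u_t|\big)+\|u_t\|_{L^2(\CC)}+\sup_\CC\big(\rho|\na U|+\rho^2|U_t|\big).
\]
Let $\eta=\max\eta_\varrho$ if $\beta=\frac12$, and $\eta=\sum\eta_\varrho$ if $\beta=1$.

Let $v_2$ be the heat potential of the right side of \eqref{eq-v}, with $G,F,\RR$ restricted to $\CC$. At a point with $|x|=r$, the annulus $A_\varrho$ of radius $\varrho$ contributes at most
\[
\frac C{r+\varrho}\Big(\|G\|_{L^\infty_tL^1(A_\varrho)}+\|F\|_{L^2_tL^1(A_\varrho)}\Big)\le C\eta_\varrho X\Big(\frac\rho\varrho\Big)^\beta\frac\varrho{r+\varrho}.
\]
When $\varrho\asymp r$, the last time interval of length $r^2$ is estimated by the pointwise bounds instead, with the same result. The disc $B_\La$ contributes $O(\La/r)$, by $|d|\le2$ and the energy bounds. Hence, for $r\ge2\La$,
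\[
(r/\rho)^\beta|v_2|\le C\eta X+O(\mathcal E),\qquad\mathcal E:=(\La/\rho)^\beta+\rho^2\sup|\RR|,
\]
with $C$ absolute. The mean of $|v_2|$ over $\CC$ obeys the same bound. The function $v_1=v-v_2$ is caloric, of size $CX+O(\mathcal E)$ in $\CC_{\rho/2}(t_1)$.

Suppose that $U$ has coordinate $V[\pi]$, and that $X$, $\mathcal E$ and $\sup_{B_\rho}|\pi|$ are at most $\eta$; we enlarge $\eta$ if necessary. Add to $\pi$ the polynomial that corresponds to the tangential part of the Taylor polynomial of $v_1$ of degree $N$. The new $v$ is the old one minus this Taylor polynomial, up to $C\eta(X+O(\mathcal E))$ in the weighted norm.

To return from $v$ to $d$, note that $u\cdot U>0$ on the outer boundary. So $|d|\le2|v|$ on the outer annulus where $|v|\le\frac12$, and $|d|\le2$ inside it. For small $\theta$ we conclude that the new value of $X$, on $\CC_{\theta\rho}(t_1)$, satisfies
\begin{equation}\label{step}
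X_{\rm new}\le(C\theta^{N+1}+C_\theta\eta)X+O(\mathcal E),\qquad\sup_{B_\rho}|\pi_{\rm new}-\pi|\ls X+\mathcal E .
\end{equation}

\emph{Step 2: proof of \eqref{holder}.} Use \eqref{step} with $\beta=\frac12$ and constant maps $U$, so that $N$ is replaced by $0$. By \eqref{epsreg} we can take $\eta\le C\sqrt{\ve_0}$, and the factor in \eqref{step} is then at most $\theta^{1/2}$. Iterate about any time $t_1$. Since $a-\ve>\frac12$, at radius $\rho$ we get $X\ls(\bar\la(|t_1|)/\rho)^{1/2}+\rho^\gamma$. Interior estimates give \eqref{holder}, and hence the continuity of $u_*$. Together with Proposition \ref{prop-typeII}, this also gives $\|u_t\|_{L^2(\CC_\rho(0))}\ls\rho^\gamma$, after decreasing $\gamma$.

\emph{Step 3: proof of \eqref{expansion}.} Take $\beta=1$ and $t_1=0$. There are $O(|\log\rho|)$ dyadic annuli. By Step 2, $\eta$ is as small as we wish when $C_1$ is large and $\rho$ is small. We may thus make the factor in \eqref{step} smaller than $\theta^{2a-1+3\ve}$. Start from $\pi=0$ at a small radius. By \eqref{major}, induction along $\rho\mapsto\theta\rho$ gives the following three bounds together.
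\begin{itemize}
\item $X\ls\bar\la(\rho^2)/\rho$.
\item The coefficients of degree $j$ change by $O(\bar\la(\rho^2)\rho^{-1-j})$ at each step. So they converge if $j<2a-1$, with tails of the same size, and they are $O(\rho^{-2\ve})$ if $j=2a-1$.
\item $\rho^2|\RR|\ls\rho^{N+2-C\ve}\ls\rho^{1/2}\,\bar\la(\rho^2)/\rho$.
\end{itemize}
Replace the convergent coefficients by their limits. The bounds on derivatives follow from interior estimates for the linear equation satisfied by $w-V[\pi_s]$.
\end{proof}

If $\nu=\infty$, we apply Proposition \ref{prop-exp} with $\bar\la=s^a$ and $2a\notin\Z$ arbitrarily large. Letting $t\to0$ in \eqref{expansion} shows that $u_*$ is smooth. By \eqref{holder}, alternative (ii) of Theorem \ref{thm1} holds.

From now on $\nu<\infty$. We take $a=\nu$, fix a small $s_0$, and set
\begin{equation}\label{envelope}
\bar\la(s)=\max_{s'\le s_0}\ \la(-s')\min\big\{(s/s')^{\nu-\ve},(s/s')^{\nu+\ve}\big\}.
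\end{equation}
This function satisfies \eqref{major}, and $s^{\nu+\ve}\ls\bar\la(s)\ls s^{\nu-\ve}$.

\section{The dissipation estimate}\label{sec-diss}

\subsection{Windows}
Fix $M\ge2$ and let $s$ be small. We work on the time interval $[-2Ms,-s/2M]$ and call $I=[-Ms,-s/M]$ a \emph{window}. With $C$ a large constant, put
\[
\ell=|\log s|,\qquad\La=C\bar\la(4Ms),\qquad L=s^{\nu-\gamma_0},\qquad K=L/\La,\qquad V=V[\pi_{4Ms}].
\]
We choose $\gamma_0$ small, and then $\ve\ll\gamma_0$, so that
\begin{equation}\label{par}
s^{-\gamma_0/2}\le K,\qquad K^{100/\sigma}\le\min\{s^{-\gamma},s/\La^2\}.
\end{equation}
Thus $K$ dominates all powers of $\ell$, while $\sqrt s$ and $\La/\sqrt s$ absorb all the powers of $K$ that occur below. We use this without further comment.

At each time we apply to the target the minimal rotation taking the point with coordinate $V(0,t)$ to $e$. We keep the names $u,w,V$. Then $V(0,t)=0$ and $\tau=u_t+Y(u)$, where $Y$ is a Killing field of size $O(K)$. The point $u_*(0)$ now has coordinate $O(Ks)$. The derivatives of $V$ that we need are $O(K)$. The error of $V$ in the equation is $O(s^{1/4}\La/s)$ in $L^2(B_{\sqrt s})$. Set
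\[
f=w-V,\qquad b^+(t)=V_\zb(0,t),\qquad b^-(t)=V_z(0,t).
\]
For $\La\le r\le\sqrt s$ we have $|w|\le1$ and
\begin{equation}\label{pointwise}
|f|+r|\na f|+r^2|f_t|\ls\La/r,\qquad|w|\ls\La/r+K^{-1}.
\end{equation}

Before the rotation, $b^\pm$ are polynomials in $t$ in which only the highest coefficient can depend on $s$. The rotation multiplies them by $(1+|V(0,t)|^2)^{-1}$. Hence, for each sign,
\begin{equation}\label{mono}
b^\pm=(1+o(1))\,\mathsf b\,t^j,\qquad|\dot b^\pm|\ls|b^\pm|/s .
\end{equation}
Here either $j+1<\nu$ and $\mathsf b\ne0$ is independent of $s$, or $j+1\ge\nu$ and $|\mathsf b|\ls s^{-C\ve}$.

Define the relative velocity $\sv=u_t-(1-\chi_L)V_t\pd_w$, and
\[
\DD(t)=\|\sv\|_{L^2(B_{\sqrt s})}+\frac\La{\sqrt s}\|\tau\|_{L^2(\R^2)}+\frac\La s,\qquad\TT=\sqrt\ell\,\DD .
\]
We have $\tau=\sv+O(K)$ in $B_{\sqrt s}$, and $|\tau|\ls r^{\gamma-2}$ for small $r\ge\sqrt s$. Therefore $\|\tau\min\{1,L/r\}\|_{L^2}\ls\DD$, and \eqref{hopf} gives
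\begin{equation}\label{hopfL}
\big\||p||q|\big\|_{L^{2,\infty}(B_{4L})}\ls\DD .
\end{equation}
Let $\alpha^\pm(t)\ls1$ be the numbers of Lemma \ref{lem-static} for $u(\La\,\cdot,t)$, with $\delta=\min\{1,C\La\DD\}$. When $\delta=1$, \eqref{st1} and \eqref{st2} hold trivially.

\subsection{The dipole expansion}
We write $O_4(X)$ for a function whose $L^4$ mean over each dyadic annulus is $O(X)$. Let $\NN=f_t-\Delta f$.

\begin{lemma}\label{lem-dipole}
There are $P^\pm(t)$ with $|P^\pm|\ls\alpha^\pm\La$ such that, for $3\La\le r\le\sqrt s$,
\begin{gather}
f_z=-\frac{P^+}{z^2}+O\Big(\frac{\alpha^+\La^2}{r^3}\Big)+O_4(\TT),\qquad
f_\zb=-\frac{P^-}{\zb^2}+O\Big(\frac{\alpha^-\La^2}{r^3}\Big)+O_4(\TT),\label{dip1}\\
f=\frac{P^+}z+\frac{P^-}\zb+O\Big((\alpha^++\alpha^-)\frac{\La^2}{r^2}+\sqrt s\,\TT\Big).\label{dip2}
\end{gather}
Moreover $|b^\pm|\ls\alpha^\mp/\La+\TT$, so that $|b^\pm|\alpha^\pm\ls\TT$. Finally,
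\begin{equation}\label{law0}
b^+=\frac1{4\pi}\int_{3\La<r<\sqrt s}\frac{f_t}\zb\,dx+O(\DD/\alpha^+).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf h=\|\NN\|_{L^2(L<r<\sqrt s)}$. We first prove the bounds with $\TT'=\sqrt\ell(\DD+\mathsf h)$ in place of $\TT$.

For $r\le L$ we have $|\NN|\ls(\La/r)|p||q|+K$. By \eqref{hopfL}, the Cauchy transform of this part of $\NN$ is $O_4(\DD)$, and $\int_{\La<r<L}|\NN|/r\ls\DD$. The rest of $\Delta f$ is $O(\DD+\mathsf h)$ in $L^2$, so its Cauchy transform is $O_4(\TT')$.

Choose $\varrho\in[2\La,\frac52\La]$ with $\int_{\pd B_\varrho}|p|\ls\alpha^+$ and $\int_{\pd B_\varrho}|q|\ls\alpha^-$. On this circle $\int zw_z\,d\theta=\int\zb w_\zb\,d\theta$. By \eqref{res} and its reflection, this number is
\[
O\big(\La\DD+(\alpha^++\alpha^-)\min\{\alpha^+,\alpha^-\}\big)=O(\La\DD).
\]
Apply the Cauchy--Pompeiu formula to $f_z$ on $\varrho<r<\sqrt s$. For $r\le\sqrt s/2$ the outer circle contributes $O(\La/s)$. On the inner circle $f_z=w_z-b^-+O(K\La)$, and the constant $b^-$ contributes nothing. So this circle gives a Laurent series in $1/z$, with residue $O(\La\DD)$ and with coefficient of $z^{-k}$ of size $O(\alpha^+\varrho^{k-1})$. The same applies to $f_\zb$, and \eqref{dip1} follows. For $r\ge\sqrt s/2$ it is contained in \eqref{pointwise}. Integrating inwards from $r=\sqrt s$ gives \eqref{dip2}.

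Let $h(r)$ be the circular mean of $f_\zb$. Then
\begin{equation}\label{hmean}
h(\sqrt s)-h(\varrho)=\frac1{4\pi}\int_{\varrho<r<\sqrt s}\frac{\Delta f}\zb,\qquad h(\sqrt s)=O(\La/s),\qquad h(\varrho)=-b^++O(\alpha^-/\La).
\end{equation}
Hence $|b^+|\ls\alpha^-/\La+\TT'$, and similarly for $b^-$.

For $r\ge L$, up to the error of $V$,
\begin{equation}\label{null}
|\NN|\ls K^{-1}\big(|b^+f_z|+|b^-f_\zb|+|f_zf_\zb|\big)+Kr|\na f|+K^2|f| .
\end{equation}
Each of the three products has $L^2$ norm $O(\TT')$. This follows from the bounds just proved, from \eqref{pointwise}, and from $\alpha^+\alpha^-\ls\La\DD$. Thus $\mathsf h\ls K^{-1}\TT'$. Absorbing, we get $\mathsf h\ls K^{-1}\TT$ and $\TT'\ls\TT$. Finally, \eqref{law0} follows from \eqref{hmean}, since $\int|\NN|/r\ls\DD$ and $\alpha^-/\La\ls\DD/\alpha^+$.
\end{proof}

\subsection{The relative energy}
\begin{prop}\label{prop-diss}
On every window, $\int_I\DD^2dt\ls\ell\La^2/s$.
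\end{prop}

\begin{proof}
By \eqref{mono} and a reflection we may assume that $|b^+|\ls b:=|b^-|$ at all times. Then
\begin{equation}\label{compl}
b\,\alpha^-+|b^+|(\alpha^++\alpha^-)\ls\TT,\qquad|V|+r|\na V|+s|V_t|\ls m:=br+Kr^2 .
\end{equation}
In this proof write $\chi=\chi_L$, $\zeta=\chi_{\sqrt s/2}$ and $A=B_{2L}\setminus B_L$. All integrals are restricted to $B_{\sqrt s}$. Put $\tilde q=q-(1-\chi)V_\zb\pd_w$. For $r\ge\La$ we have $\tilde q=f_\zb+\chi V_\zb$. By \eqref{dip1}, \eqref{pointwise} and \eqref{compl}, $\|(m/r)\tilde q\|_{L^2(r>L)}\ls\TT$ and $\|r\tilde q\|_{L^2(r>L)}\ls\sqrt\ell\La$. Likewise
\begin{equation}\label{mq}
K^{-1}\int_{r>L}m|\tilde q|^2+L^{-1}\int_Am|\tilde q|\ls\La\TT .
\end{equation}

\emph{Step 1: the energy is almost quantized.} We claim that, for an integer $k$ independent of $t$,
\begin{equation}\label{quant}
\Big|\int\zeta^2|\tilde q|^2-4\pi k\Big|\ls\La\TT .
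\end{equation}
Suppose first that $\alpha^-\le\alpha^+$, so that $(\alpha^-)^2\ls\La\DD$. The disc $B_{2\La}$ is handled by \eqref{st2}. By \eqref{dip1} and \eqref{pointwise}, its complement contributes at most a constant times
\[
(\alpha^-)^2+K^2L^2+\sum_{\varrho\text{ dyadic}}\min\{\varrho^2\TT^2,\La^2/\varrho^2\}\ls\La\TT .
\]

If $\alpha^+\le\alpha^-$, consider the map with coordinate $\hat w=w-(1-\chi)V$. The same argument puts $\int\zeta^2|\hat p|^2$ within $O(\La\TT)$ of $4\pi\Z$. By \eqref{iso}, $\int\zeta^2\hat J$ is within $O(\La^2/s)$ of $4\pi\Z$. For $r\ge L$ we have $\hat w_\zb=\tilde q+\chi_\zb V$ and $|g(\hat w)-g(w)|\ls m/K$. So \eqref{mq} gives $\int\zeta^2(|\hat q|^2-|\tilde q|^2)=O(\La\TT)$.

This proves \eqref{quant} with $k$ depending on $t$. Now $\|\tilde q-q\|_{L^2}=o(1)$, and
\[
\frac d{dt}\int\zeta^2|q|^2=O\big(\|\tau\|_{L^2}^2+\|\tau\|_{L^2}/\sqrt s\big).
\]
Hence $\int\zeta^2|\tilde q|^2$ has oscillation $o(1)$ in time, and one integer serves for all $t$.

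\emph{Step 2: evolution.} From $D_tq=D_\zb u_t$ and $4D_zq=u_t+Y(u)$ we compute
\begin{align*}
D_t\tilde q&=D_\zb\sv+E_1,\qquad E_1=-(1-\chi)\Gamma(w)(V_\zb\sv-V_t\tilde q)-\chi_\zb V_t,\\
4D_z\tilde q&=\sv+4\chi_zV_\zb+E_2 .
\end{align*}
Up to the error of $V$,
\[
E_2=Y(u)-(1-\chi)\big[Y(V)+4\big(\Gamma(w)w_z-\Gamma(V)V_z\big)V_\zb\big].
\]
As in \eqref{null}, $\|E_2\|_{L^2}\ls K^{-1}\TT$. By \eqref{mq}, $\int|E_1||\tilde q|\ls K^{-1}\TT^2+\La\TT/s$. The terms containing $\na\zeta$ are $O(\La^2/s^2)$. An integration by parts therefore gives
\[
\frac d{dt}\int\zeta^2|\tilde q|^2+\frac12\int\zeta^2|\sv|^2=-2\Re\int g(w)\,\sv\,\chi_\zb\overline{V_\zb}+O\big(K^{-1}\TT^2+\La\TT/s\big).
\]

In the integral on the right we replace $V_\zb$ by $b^+$, $\sv$ by $f_t$, and $g(w)$ by $4$. The errors are $O(KL\DD)$, $O(K^2L^2)$ and $O(|b^+|\sup_A|w|^2\,\DD)$. The last one is $O(K^{-1}\TT^2)$, because $|b^+|\sup_A|w|\ls\TT$ by \eqref{dip2} and \eqref{compl}. What remains is $-8\Re(\overline{b^+}\dot\Pi)$, where $\Pi=\int f\chi_\zb$. The same two estimates give $|b^+\Pi|\ls\La\TT$. By \eqref{mono} and \eqref{quant}, the function
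\[
\mathcal F=\int\zeta^2|\tilde q|^2-4\pi k+8\Re(\overline{b^+}\Pi)
\]
satisfies
\[
|\mathcal F|\ls\La\TT,\qquad\dot{\mathcal F}+\tfrac12\|\zeta\sv\|_{L^2}^2\ls K^{-1}\TT^2+\La\TT/s .
\]
Multiply by $\vartheta^2$, where $\vartheta(t)$ is a cutoff equal to $1$ on $I$, and integrate. Since $\int(\DD-\|\zeta\sv\|_{L^2})^2dt\ls\La^2/s$, we obtain
\[
\int\vartheta^2\DD^2\ls\frac\ell K\int\vartheta^2\DD^2+\frac{\sqrt\ell\La}s\int\vartheta\DD+\frac{\La^2}s .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The blow-up profile}\label{sec-prof}

Call $t\in I$ \emph{good} if $\DD(t)\le\ell^3\La/s$. By Proposition \ref{prop-diss}, the other times have measure $O(s\ell^{-5})$. Let $\MM_\varrho(t)$ be the moment \eqref{def-M} of $u(t)$, taken with respect to the point $u_*(0)$.

At a good time, and for $3\La\le r\ls L$, Lemma \ref{lem-dipole} gives $w=P^+/z+P^-/\zb+O(\La^2/r^2)$. The corresponding expansion of $r\na w$ holds in the sense of $O_4$. Suppose that the weight $\phi$ in \eqref{def-M} is supported in an annulus. Then the two dipoles contribute, to second order, a multiple of $(|P^+|^2+|P^-|^2)\int(\phi/r^2)'dr=0$. Summing over dyadic annuli, we get at good times
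\begin{equation}\label{cutoff}
|\MM_\varrho-\MM_{\varrho'}|\ls\La^3/\varrho\qquad\text{for }3\La\le\varrho\le\varrho'\ls L .
\end{equation}

\begin{prop}\label{prop-virial}
On every window, $|\MM_L(t)|\ls\ell K^{-\sigma}\La^2=o(\La^2)$.
\end{prop}

\begin{proof}
It suffices to show that $\int_I|\dot\MM_L|\,dt\ls\ell K^{-\sigma}\La^2$. Indeed, we can then add these bounds over the windows at the scales $2^{-j}s$. We pass from one window to the next at a common good time by \eqref{cutoff}, and we use $|\MM_L|\ls L^2\to0$.

Let $X_e=e-(u\cdot e)u$. By \eqref{locen}, in the fixed frame,
\[
\dot\MM_L=-2\int\phi|\tau|^2-\int\psi\,(ru_r-X_{u_*(0)})\cdot\tau .
\]
For any $e\in\Sp$ we have $D_\zb X_e=-(u\cdot e)q$. Integration by parts gives
\begin{align}
\int\psi\,ru_r\cdot\tau&=-2\int\psi'\langle e^{i\theta}zp,q\rangle,\label{poh}\\
\int\psi\,(ru_r-X_e)\cdot\tau&=-2\int\psi'\langle e^{i\theta}(zp-X_e),q\rangle-4\int\psi\,(u\cdot e)|q|^2 .\label{poh2}
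\end{align}

These expressions are invariant under dilations. We rescale space by $\La$, so that $\psi'$ is supported in $A=B_{2K}\setminus B_K$, and we put $\delta_1=\La\TT$. We claim that
\begin{equation}\label{Mdot}
|\dot\MM_L|\ls\delta_1\big(K^{-\sigma}+K^3\delta_1^{\sigma/2}+K^2\delta_1\sqrt s/\La\big).
\end{equation}
Since $\int_I\delta_1^2\ls\ell^2\La^4/s$, this gives the result by H\"older's inequality and \eqref{par}.

The claim is clear if $\delta_1\ge1$, so let $\delta_1<1$. We have $\int\phi|\tau|^2\ls K^2\delta_1^2$. Put $\eta=K\La+\delta_1$, and note that $\eta\ls\sqrt{\delta_1}(K\sqrt s+\sqrt{\delta_1})$. For $3\le r\le2K$, Lemma \ref{lem-dipole} reads
\[
w_z=-\frac{P^+}{\La z^2}+O(\alpha^+r^{-3})+O_4(\eta),\qquad w_\zb=-\frac{P^-}{\La\zb^2}+O(\alpha^-r^{-3})+O_4(\eta).
\]
The bound for $b^+$ gives in addition $w_\zb=O_4(\alpha^-+\delta_1)$.

Let $w_0$ be the mean of $w$ over $A$, and $e_0$ the corresponding point. By \eqref{dip2}, its distance from $u_*(0)$ is $O(K^{-2}+\delta_1\sqrt s/\La)$. Replacing $u_*(0)$ by $e_0$ costs $K\delta_1$ times this distance, which is admissible in \eqref{Mdot}. After a reflection $\alpha^-\le\alpha^+$. There are two cases.

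\emph{Case 1: $(\alpha^+)^2\ge K\delta_1$.} Then $(\alpha^-)^2\ls\delta_1/K$. On $A$ we have $X_{e_0}=-(w-w_0)+O(|w-w_0|^2)$. The dipole $P^+$ cancels in $zp-X_{e_0}$, and so
\[
zp-X_{e_0}=O_4(\alpha^+K^{-2}+\alpha^-K^{-1}+K\eta).
\]
The first term on the right of \eqref{poh2} is therefore bounded by
\[
CK(\alpha^+K^{-2}+\alpha^-K^{-1}+K\eta)(\alpha^-+\delta_1)\ls\delta_1/K+K^2\eta\sqrt{\delta_1}.
\]
By \eqref{st2}, the second term is $O(\delta_1K^{-\sigma}+K^2\eta^2)$.

\emph{Case 2: $(\alpha^+)^2<K\delta_1$.} Then \eqref{poh} is $O(\delta_1/K+K^2\eta^2)$. By \eqref{st1} and the Sobolev--Poincar\'e inequality,
\[
\Big|\int\psi X_{e_0}\cdot\tau\Big|\ls\delta_1\|u-e_0\|_{L^2(B_{2K})}\ls\delta_1\|\na u\|_{L^1(B_{2K})}\ls K^3\delta_1^{1+\sigma/2}.
\]
In both cases \eqref{Mdot} follows.
\end{proof}

With $\sL=\log(\sqrt s/3\La)\asymp\ell$, define the averaged dipoles
\[
\bP^+=\frac1{2\pi\sL}\int_{3\La<r<\sqrt s}\frac f\zb\,dx,\qquad\bP^-=\frac1{2\pi\sL}\int_{3\La<r<\sqrt s}\frac fz\,dx .
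\]
We have $|\bP^\pm|\ls\La$ and $|\dot\bP^\pm|\ls\DD/\sqrt\ell$. By Proposition \ref{prop-diss}, \eqref{dip2} and \eqref{pointwise},
\begin{equation}\label{H1}
\int_I|\dot\bP^\pm|^2\ls\La^2/s,\qquad\bP^\pm=P^\pm+O(\La\ell^{-1}\log\ell)\ \text{ at good times}.
\end{equation}

\begin{prop}\label{prop-profile}
Take a sequence of windows with $s\to0$, and times $t\in I$ such that $\bP^\pm(t)/\La\to\mathsf c^\pm$. Then $\mathsf c^+\mathsf c^-=0$. The maps $u(\La\,\cdot,t)$ converge in $L^2_{\rm loc}$ to the map $\omega$ with coordinate $\mathsf c^+/z+\mathsf c^-/\zb$. Their energy measures converge to $|\na\omega|^2dy$ plus a multiple of $\delta_0$, with total mass $\mm$. In particular
\[
\la(t)/\La\to c_0(|\mathsf c^+|+|\mathsf c^-|),\qquad\text{where }8\pi/(1+c_0^2)=\ve_0 .
\]
\end{prop}

\begin{proof}
Each $t$ is within $O(s\ell^{-5})$ of a good time. Between the two times, $\int\|\tau\|_{L^2(B_L)}dt\ls\La\ell^{-2}$. By \eqref{locen} and \eqref{H1} we may therefore assume that $t$ is good.

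The rescaled maps then have tension tending to $0$. Along a subsequence they converge weakly to a harmonic map $\omega$, and their energy measures converge to $|\na\omega|^2dy+\mu_0$ with $\mu_0\ge0$. By \eqref{expansion}, $\mu_0$ has compact support and the total mass is $\mm$. By \eqref{dip2}, the dipoles of $\omega$ at infinity are $\mathsf c^\pm$. Proposition \ref{prop-virial} and \eqref{cutoff} give
\[
\lim_{\varrho\to\infty}\MM_\varrho[\omega]+\int|y|^2d\mu_0=0 .
\]
By Lemma \ref{lem-rigid} both terms vanish, and the conclusions follow.
\end{proof}

\section{Dynamics of the parameters and proof of the main results}\label{sec-dyn}

At good times with $|\bP^\pm|\ge c\La$ we have $\alpha^\pm\gtrsim c$. There \eqref{law0} becomes
\begin{equation}\label{law}
\dot\bP^\pm=\frac{2b^\pm}{\sL}+O\Big(\frac\DD{c\,\ell}\Big).
\end{equation}
For fixed $c$, the error has integral $O(\La\ell^{-1/2})$ over a window. By \eqref{H1}, the times that are not good contribute $O(\La\ell^{-5/2})$ to $\int|\dot\bP^\pm|$.

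\subsection{The order is an integer}
Call $s$ a \emph{peak} if $\bar\la(s)=\la(-s)$; these are the P\'olya peaks of classical function theory. Every maximizer in \eqref{envelope} is a peak. Peaks accumulate at $0$, since otherwise $\la=O(|t|^{\nu+\ve})$.

\begin{lemma}\label{lem-peak}
The order $\nu$ is an integer $n$. Every sequence of peaks $s\to0$ has a subsequence along which $\bP^\pm(st)/\bar\la(s)\to\sP^\pm(t)$, locally uniformly on $(-\infty,0)$. For one of the signs, say $+$,
\begin{equation}\label{limitP}
\sP^+(t)=a_0+a_1t^n\ne0,\qquad\sP^-(t)=0\qquad\text{for }t\le-1,
\end{equation}
and $|a_1|\asymp1$ with constants independent of the sequence.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{H1}. By Proposition \ref{prop-profile}, the limits for different $M$ agree, $\sP^+\sP^-=0$, and
\[
c_0(|\sP^+|+|\sP^-|)\le\max\{|t|^{\nu-\ve},|t|^{\nu+\ve}\},\qquad\text{with equality at }t=-1 .
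\]
Say $\sP^+(-1)\ne0$. Apply \eqref{law} and \eqref{mono} on the component of $\{\sP^+\ne0\}$ that contains $-1$. We find that $2\mathsf bs^{j+1}/((j+1)\sL\bar\la(s))$ has a finite limit $a_1$, and that $\sP^+=a_0+a_1t^{j+1}$ on this component. By \eqref{H1}, $|a_1|\ls1$.

Write $\sP^+(t)/\sP^+(-1)=1+\xi(|t|^{j+1}-1)$. The equality at $t=-1$ forces $|(j+1)\Re\xi-\nu|\le\ve$. Hence $|a_1|\gtrsim1$, and $\sP^+$ has no zero in $t\le-1$. Now $|\mathsf b|s^{j+1}\asymp\ell\bar\la(s)$. By the alternatives listed after \eqref{mono}, and since $\ve$ is small, this is possible only if $j+1=\nu$.
\end{proof}

Thus each small peak has a sign. Put $\mu(s)=\bar\la(s)s^{-n}$.

\subsection{The equation for the amplitude}
\begin{lemma}\label{lem-amp}
There are functions $A^\pm(t)$, independent of the window, with the following properties. On each window the coefficient of $t^{n-1}$ in the polynomial $b^\pm$ is $A^\pm(t)+O(\mu)$, and $|t\dot A^\pm|\ls\mu$. At good times,
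\begin{equation}\label{amp}
|t|\dot A^\pm=-\frac n4\,t^{-n}P^\pm+O(\mu/K).
\end{equation}
\end{lemma}

\begin{proof}
We work in the fixed frame, which changes $f$ by a factor $1+O(Ks)$. Let $f^0=w-V[\pi_0]$. With $\rho^2=r^2+|t|$, Proposition \ref{prop-exp} gives $|f^0|+r|\na f^0|\ls\rho^{2n-2\ve}/r$. Let $L=|t|^{n-\gamma_0}$, let $\zeta_0$ be a fixed cutoff near the origin, and define
\[
A^+(t)=A_0^++\int\zeta_0(1-\chi_L)f^0\,\mathcal G\,dx,\qquad
\mathcal G=\frac1{(n-1)!}\,\pd_s^{n-1}\Big(\frac{z\,e^{-r^2/4s}}{16\pi s^2}\Big)\Big|_{s=|t|}.
\]
Here $A_0^+$ is the coefficient of $t^{n-1}$ in $\pd_\zb V[\pi_0](0,t)$.

The kernel $\mathcal G$ solves the backward heat equation. For a caloric polynomial $H$, the integral $\int H\mathcal G$ is the coefficient of $t^{n-1}$ in $H_\zb(0,t)$. Up to terms of higher degree, $V[\pi_s]-V[\pi_0]$ is the caloric extension of $\pi'_s$. So the first assertion follows from \eqref{expansion} at the scales $2^js$, $j\ge0$.

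To compute $\dot A^+$, note that
\[
|(\pd_t-\Delta)f^0|\ls|w||\na f^0|^2+|\na f^0|+|f^0|+\rho^{2n-1},\qquad|\mathcal G|\ls s^{-n-1}re^{-r^2/8|t|}.
\]
The product of these has integral $O(s^{-1+2\gamma_0-3\ve})=O(\mu/Ks)$ over $r\ge L$. The terms containing $\na\zeta_0$ or $\pd_t\chi_L$ are smaller. There remains
\[
\int(2\na\chi_L\cdot\na f^0+f^0\Delta\chi_L)\,\mathcal G .
\]
On $r\asymp L$ we have $\mathcal G=\frac{(-1)^{n-1}n}{16\pi|t|^{n+1}}\,z\,(1+O(L^2/s))$. The smooth part $V-V[\pi_0]$ of $f^0$ contributes $O(L^2s^{-2-C\ve})$. The part $f$ contributes $O(\mu/s)$ at all times. At good times $f=P^+/z+P^-/\zb+O(K^{-2})$, so that
\[
\int(2\na\chi_L\cdot\na f+f\Delta\chi_L)\,z=4\pi P^++O(\La/K).
\]
This gives \eqref{amp}. The function $A^-$ is defined by reflection.
\end{proof}

By the proof of Lemma \ref{lem-peak}, at peaks of sign $\pm$ we have
\begin{equation}\label{Amu}
a_1=\lim\frac{2A^\pm}{n\sL\mu},\qquad|A^\pm|\asymp\ell\mu .
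\end{equation}

\subsection{Peaks occur at all scales}
A \emph{gap} is an interval $(s_2,s_1)$ whose endpoints are peaks and which contains no peak.

\begin{lemma}\label{lem-gap}
The ratios $s_1/s_2$ of the gaps are bounded, and all small peaks have the same sign.
\end{lemma}

\begin{proof}
By \eqref{limitP}, two small peaks with bounded ratio have the same sign. It is therefore enough to prove the first statement. Write $\mu_i,\ell_i$ for the values of $\mu,\ell$ at $s_i$. On a gap,
\[
\mu(s)=\max\{\mu_1(s/s_1)^\ve,\ \mu_2(s/s_2)^{-\ve}\}.
\]
By Lemma \ref{lem-amp}, both amplitudes change by $O(\mu_1+\mu_2)$ across it.

Consider a sequence of gaps with $s_1/s_2\to\infty$. By \eqref{limitP} at $s_2$, we have $\liminf\mu(Rs_2)/\mu_2\ge c>0$ for all large $R$. Fix such an $R$ with $R^{-\ve}<c/2$. At $s=Rs_2$ the first term in the maximum must then be the larger one. Hence $\mu_2\ls\mu_1(s_2/s_1)^\ve$, and $\ell_2\mu_2=o(\ell_1\mu_1)$.

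By \eqref{Amu}, the amplitude belonging to the sign of $s_1$ still has size $\ell_1\mu_1$ at $s_2$. The amplitude belonging to the sign of $s_2$ has size $\ell_2\mu_2$ there. So there is $R_0$ with the following property. Every sufficiently late gap with ratio above $R_0$, which we call \emph{long}, changes the sign. If the new sign is $+$, then $|A^+|\le\frac1{10}|A^-|$ at its end $s_2$, and symmetrically for $-$.

Suppose that there are infinitely many long gaps. Consider the run of peaks, say of sign $+$, between two consecutive ones. Along the run $\mu\asymp|A^+|/\ell$. Leave aside a large fixed number of dyadic windows at its end. On each of the other windows, \eqref{limitP} at a much later peak of the run shows that $\bP^+$ equals $2A^+t^n/(n\sL)$ up to a small relative error. By \eqref{amp}, $|A^+|$ decreases across such a window.

On these windows $|P^-|\ls\alpha^-\La\ls\La^2\DD$ at good times. So $A^-$ changes across each of them by only $O(\mu\ell^{-5})=O(|A^+|\ell^{-6})$, and these changes are summable. On the windows left aside, and across the next long gap, both amplitudes change by $o(|A^+|+|A^-|)$. Thus $|A^+|\le\frac15|A^-|$ at the end of the second long gap. But the new sign there is $-$, so $0<|A^-|\le\frac1{10}|A^+|$. This is a contradiction.
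\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
The case $\nu=\infty$ was treated in Section \ref{sec-exp}, and the two alternatives clearly exclude each other. Let $\nu=n<\infty$. After a reflection, all small peaks have sign $+$. By Lemmas \ref{lem-peak} and \ref{lem-gap} and by \eqref{Amu}, on every window with $M=2$,
\[
|\bP^+|\asymp\La\asymp|A^+|s^n/\ell,\qquad b^+=A^+t^{n-1}\big(1+O(\ell^{-1})\big).
\]
From one dyadic window to the next, $A^+$ and $\sL$ change by a factor $1+O(\ell^{-1})$. At a common good time the two functions $\bP^+$ differ by $O(\La\ell^{-1}\log\ell)$. Integrating \eqref{law} from $t$ to $0$, window by window, we obtain
\begin{equation}\label{Pfinal}
\bP^+(t)=\frac{2A^+(t)\,t^n}{n\sL}\big(1+O(\ell^{-1/2})\big).
\end{equation}
Insert this in \eqref{amp}, and use $\ell=|\log|t||$ as the variable. Then
\[
\frac d{d\ell}\log A^+=-\frac1{2\sL}+\mathsf e(\ell),\qquad\int_\ell^{\ell+1}|\mathsf e|\ls\ell^{-3/2}.
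\]
Since $\sL\asymp\ell$, this first gives $\log|A^+|=O(\log\ell)$. Hence $2\sL=(2n-1)\ell+O(\log\ell)$. Using the equation again, we see that $\ell^{1/(2n-1)}A^+$ converges to a nonzero complex number. By \eqref{Pfinal},
\[
\bP^+(t)=(\kappa_*+o(1))\,|t|^n\,\big|\log|t|\big|^{-\frac{2n}{2n-1}},\qquad\kappa_*\in\mathbb C\setminus\{0\}.
\]

Take $\kappa=|\kappa_*|$. By Proposition \ref{prop-profile}, $u^t$ converges to the map with coordinate $\kappa_*/(\kappa z)$, and the energy measures converge as stated. This map, and also its reflection, has the form $QW$ with $Q\in O(3)$ and $QW(\infty)=u_*(0)$. No energy concentrates away from the origin, so by $\ve$-regularity the convergence is smooth there. \qed

\medskip
Corollary \ref{cor1} follows at once from the two alternatives.

For Corollary \ref{cor2}, extend $u_1,u_2$ evenly and $u_3$ oddly across $\pd\R^2_+$, as in \cite{CL,LSWZ}. The result is a smooth solution on $\R^2$ with finite energy, to which Theorem \ref{thm1} applies. At a boundary point the limit $QW$ inherits the symmetry. It therefore maps $\pd\R^2_+$ to $\Sigma$ and $\R^2_+$ onto a hemisphere, with energy $4\pi$. \qed

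\end{document}
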